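\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb K}
\newcommand{\Kbar}{\overline{\mathbb K}}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[Reconstruction from low border skew rank]{Polynomial-time reconstruction from low border skew rank and a fermionic version of Vidal's theorem}
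\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every alternating tensor in $\Lambda^d(\K^n)$ of border skew rank at most $r$ can be reconstructed from evaluations in time polynomial in $n$ and $r$, for all orders $d$ and without any Kruskal or genericity condition. The output is an arithmetic circuit, so limits of sums of $r$ Slater determinants have circuits of polynomial size. The same holds for sums of fermionic Gaussian states. As a consequence, a quantum computation can be simulated classically in polynomial time whenever its border Gaussian rank stays polynomially bounded.
\end{abstract}

\maketitle

\section{Introduction}

An alternating tensor $T\in\Lambda^d(\K^n)$ has $\binom nd$ coordinates. If it has a skew decomposition
\begin{align}\label{eq:decomp}
T=\sum_{i=1}^r a_{i1}\wedge\dots\wedge a_{id},\qquad (a_{ij}\in\K^n),
\end{align}
then $rdn$ numbers suffice to describe it. The summands are called \emph{Slater determinants}, and such sums are a standard way to store states of $d$ fermions. Finding the short description is another matter. Already for ordinary tensors of order three, computing the rank is NP-hard \cite{Has90}. A shortest decomposition need not be unique. And if $T$ only has \emph{border} skew rank $r$, that is, if it is a limit of sums \eqref{eq:decomp}, then there may be no decomposition of length $r$ at all.

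Kruskal-type conditions remove these obstacles. For $d=3$, Blomenhofer and Lovitz \cite{BL26} give such a condition under which \eqref{eq:decomp} is unique, its length is the border skew rank, and it can be computed. For ordinary tensors there is also a way around the obstacles that needs no condition. A tensor of border rank $r$, of any order, is a matrix product state of bond dimension $r$, and this representation can be computed from polynomially many evaluations \cite{Nis91,BBBKV00,KS06}. That route is closed for alternating tensors. A single general Slater determinant in $\Lambda^d(\K^{2d})$ has bond dimension $2^d$, for every ordering of the standard basis.

\subsection{Main results}
We give a substitute for matrix product states that works for all tensors of low border skew rank. View $T$ as the alternating form
\[
F_T(M)=\sum_{|K|=d}T_K\det M_K,\qquad M\in\K^{d\times n},
\]
where $M_K$ consists of the columns of $M$ indexed by $K$.

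\begin{theorem}[Theorem~\ref{thm:reconstruction}]\label{thm:intro-skew}
Let $T\in\Lambda^d(\K^n)$ have border skew rank at most $r$. Given $r$ and an oracle for evaluating $F_T$, a randomized algorithm computes a division-free arithmetic circuit for $F_T$ in time $\poly(n,r)$. The queries are nonadaptive, and the polynomial does not depend on $d$.
\end{theorem}

For border rank, even the existence of a small circuit appears to be new.

\begin{cor}\label{cor:debordering}
Let $\K$ be infinite and let $Y$ be a $d\times d$ matrix of variables. Every polynomial in the Zariski closure of the set of sums $\sum_{i=1}^r\lambda_i\det(A_i+Y)$ has an arithmetic circuit of size $\poly(d,r)$.
\end{cor}

Our proof also applies to the larger class of \emph{fermionic Gaussian states}, or pure spinors. The representation behind it can be updated when a gate is applied, which gives our second main result.

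\begin{theorem}[informal]\label{thm:intro-gauss}\leavevmode
\begin{enumerate}
\item A state on $n$ modes of border Gaussian rank at most $r$ can be reconstructed in time $\poly(n,r)$ from its overlaps with Gaussian states.
\item Consider a fermionic circuit with $N$ gates, each acting on a bounded number of modes. If all intermediate states have border Gaussian rank at most $r$, then every output amplitude and every marginal probability can be computed exactly, in randomized time $\poly(n,r,N)$.
\end{enumerate}
\end{theorem}

The precise statements are Theorems~\ref{thm:reconstruction} and~\ref{thm:simulation}. In the second one, any number of the gates may be non-Gaussian, and no decomposition of any state is given to the algorithm or found by it. So a superpolynomial quantum speed-up requires superpolynomial border Gaussian rank at some point of the computation. Vidal \cite{Vid03} proved the corresponding statement for the Schmidt rank.

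These results have limits. We do not compute a decomposition, and we do not bound skew rank in terms of border skew rank. For fixed $d$ one can read all coordinates of $T$, so Theorem~\ref{thm:intro-skew} has content only when the order grows. All computations are exact, and we make no claim about noise. The exponents of the polynomials are large absolute constants, which we have not tried to reduce.

\subsection{Techniques}
We apply a random change of basis to $T$ and store only its \emph{light} coordinates. These are indexed by the sets $K$ that are close to $\{1,\dots,d\}$, in a weighted sense. For each of the remaining \emph{heavy} coordinates, we arrange some coordinates of $T$ into a matrix, which we call a \emph{window}. The heavy coordinate sits in one corner, and all other entries come earlier in a fixed order. Low border rank forces the window to have dependent rows and dependent columns. In a random basis, this determines the corner from the other entries (Section~\ref{sec:windows}).

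The main point is to choose the weights so that there are only polynomially many light sets, while every heavy set has a window (Section~\ref{sec:recurrence}). Counting only how many elements of $\{1,\dots,d\}$ were exchanged would leave $n^{\Theta(\log r)}$ light sets. Our weight also records how far the elements moved.

To evaluate $F_T$, we move from the random basis to the desired one by elementary operations. After each operation, the new light coordinates depend on slightly heavier old ones, and those are supplied by the windows (Section~\ref{sec:algorithm}). A quantum gate is handled in the same way (Section~\ref{sec:simulation}).

\subsection{Related work}
Algorithms for skew decompositions of small rank or low order are given in \cite{ABMM21,BL26}. For ordinary tensors, Sivan \cite{Siv26} recently gave a polynomial-time decomposition algorithm under Kruskal's condition. The closest relatives of Theorem~\ref{thm:intro-skew} are the learning algorithms of \cite{BBBKV00,KS06}, which also return a circuit in place of a decomposition. They require flattenings of polynomial rank. Corollary~\ref{cor:debordering} may be compared with the results for a single symbolic determinant with coefficient matrices of rank one \cite{CGGR23}, and for sums of a bounded number of products of linear forms \cite{DDS21}.

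Gaussian circuits can be simulated efficiently \cite{Val02,TD02}. Simulation by sums of Gaussian states is studied in \cite{BG17,CS23,DK24,ROK24}. Those methods work with explicit decompositions, whose length in general multiplies at each non-Gaussian gate. States prepared with logarithmically many non-Gaussian gates can be learned from copies \cite{MH25}. That access model is weaker than ours, and the class of states is smaller.

Several ingredients of our proof are borrowed. Recovering an entry from a rank condition is the idea of flat extensions \cite{CF96,BCMT10}. That a generic shift moves all information into few coefficients is known as rank concentration \cite{ASS13}, and our weight is modelled on the cone size of \cite{FGS18}. For Gaussian states, we use blocks of very different sizes, as Limaye, Srinivasan and Tavenas do in \cite{LST21}.

\subsection{Model of computation}
In Sections~\ref{sec:recurrence} and~\ref{sec:algorithm}, each field operation, zero test and oracle call counts as one step, and so does drawing a random element of a fixed finite set $\Sigma\subseteq\K$. The field may have any characteristic. It must have at least $(nr)^C$ elements, for an absolute constant $C$. In Section~\ref{sec:simulation} we count bit operations. Randomized algorithms succeed with probability at least $2/3$.

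\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
Let $n\ge2$ and $[n]=\{1,\dots,n\}$. The exterior algebra of $\K^n$ has the standard basis $e_K$, $K\subseteq[n]$, and $T_K$ denotes the coordinate of $T$ at $e_K$. We write $c_i^+$ for the operator $T\mapsto e_i\wedge T$ and $c_i$ for its transpose. These operators square to zero and satisfy $c_ic_i^++c_i^+c_i=1$. Operators with different indices anticommute. The symmetric difference of sets is denoted by $\triangle$.

\subsection{Slater determinants and Gaussian states}
We treat two cases in parallel.
\begin{itemize}
\item[(S)] The \emph{index sets} are the $d$-element subsets of $[n]$, and $K_0=[d]$. The \emph{generators} are the operators $E=c_i^+c_j$ with $i\ne j$.
\item[(G)] The \emph{index sets} are the subsets of $[n]$ of even size, and $K_0=\emptyset$. The \emph{generators} are the operators $E=\gamma\gamma'$ with $\gamma\in\{c_i,c_i^+\}$, $\gamma'\in\{c_j,c_j^+\}$ and $i\ne j$.
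\end{itemize}
In both cases, a \emph{tensor} is a linear combination of the $e_K$ with $K$ an index set. An \emph{elementary operator} is an operator $1+xE$, where $E$ is a generator and $x$ is a scalar. Its inverse is $1-xE$. Over $\Kbar$, the elementary operators generate a connected algebraic group $G$ of dimension less than $2n^2$. It is the image of $\mathrm{SL}_n$ in case (S) and of $\mathrm{Spin}_{2n}$ in case (G).

The cone $X=\Kbar\cdot Ge_{K_0}$ is closed and irreducible. It consists of the Slater determinants in case (S). Its elements are called \emph{Gaussian states} in case (G).

For $D\subseteq[n]$ and $b\in[n]$, put
\begin{align}\label{eq:gamma}
\gamma_b=\begin{cases}c_b&\text{if }b\notin D,\\ c_b^+&\text{if }b\in D,\end{cases}
\end{align}
and let $\gamma_b^+$ be the transpose of $\gamma_b$. These operators satisfy the same relations as $c_b,c_b^+$. We use the following standard facts on pure spinors; see \cite[Chapter III]{Che54}.

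\begin{prop}\label{prop:gauss}\leavevmode
\begin{enumerate}[(a)]
\item Slater determinants of even order are Gaussian. So is the wedge product of Gaussian states on two disjoint sets of basis vectors. If $S$ is Gaussian and $\gamma,\gamma'$ are linear combinations of the $c_i$ and $c_i^+$, then $\gamma\gamma'S$ is Gaussian.
\item (Wick's theorem.) Let $S$ be Gaussian with $S_D\ne0$. There is an alternating $n\times n$ matrix $A$ such that, for all even $k$ and all distinct $b_1,\dots,b_k$,
\[
(\gamma_{b_k}\cdots\gamma_{b_1}S)_D=S_D\cdot\pf\,(A_{b_ib_j})_{i,j\in[k]}.
\]
\end{enumerate}
\end{prop}

In case (G), we associate with a tensor $T$ the polynomial
\[
F_T(Y)=\sum_K T_K\pf Y_{K,K}
\]
in the entries of an alternating $n\times n$ matrix $Y$.

\subsection{Border rank and queries}
\begin{defi}
Let $\sigma_r$ be the Zariski closure of the set of sums of $r$ elements of $X$. A tensor in $\sigma_r$ has \emph{border skew rank} at most $r$ in case (S), and \emph{border Gaussian rank} at most $r$ in case (G).
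\end{defi}

The variety $\sigma_r$ is stable under $G$.

\begin{defi}
A \emph{query} to $T$ consists of an index set $K$ and a product $g$ of elementary operators. Its answer is $(gT)_K$.
\end{defi}

In case (S), the operator $g$ is induced by an $n\times n$ matrix, and $(gT)_K$ is the value of $F_T$ on the rows of this matrix indexed by $K$. In case (G), it is the overlap of $T$ with the Gaussian state $g^{\mathsf T}e_K$.

\subsection{Random group elements and divisions}
\begin{lemma}\label{lem:word}
There is an explicit sequence of $m\le 8n^4$ generators $E_1,\dots,E_m$ such that the map
\[
g(x)=(1+x_mE_m)\cdots(1+x_1E_1),\qquad x\in\Kbar^m,
\]
has dense image in $G$.
\end{lemma}
\begin{proof}
There are at most $4n^2$ generators. List all of them, and repeat the list $2n^2$ times. Let $Y_j\subseteq G$ be the closure of the image obtained with $j$ repetitions. These irreducible sets form an increasing chain, so $Y_j=Y_{j+1}$ for some $j\le\dim G$. Then $Y_j$ is stable under left multiplication by every elementary operator, and hence equals $G$.
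\end{proof}

A \emph{random element} of $G$ will mean $g(x)$ with $x$ uniform in $\Sigma^m$. By the Schwartz--Zippel lemma \cite{Sch80}, a nonzero polynomial of degree $\delta$ in $x$ vanishes with probability at most $\delta/|\Sigma|$.

\begin{lemma}[Strassen \cite{Str73}]\label{lem:divisions}
Suppose that a circuit of size $s$ with divisions computes a polynomial of degree at most $\delta$, and that we are given a point at which none of its divisors vanishes. Then a division-free circuit for the same polynomial can be constructed in time $\poly(s,\delta)$.
\end{lemma}

\section{Windows of tensors of low border rank}\label{sec:windows}

\begin{defi}
A \emph{window} at an index set $K$ consists of pairwise disjoint \emph{blocks} $B_1,\dots,B_k\subseteq[n]$, a \emph{marked element} $t_j\in B_j$ for each $j$, and a partition $[k]=\cR\sqcup\cC$. Put $D=K\triangle\{t_1,\dots,t_k\}$. In case (S), we require that the union of the blocks is either disjoint from $D$ or contained in $D$. In case (G), we require that $k$ is even.

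For a tensor $S$, the \emph{window matrix} $H(S)$ has rows indexed by $\prod_{j\in\cR}B_j$ and columns indexed by $\prod_{j\in\cC}B_j$. With $\gamma_b$ as in \eqref{eq:gamma}, its entry at $(b_1,\dots,b_k)$ is
\[
(\gamma_{b_k}\cdots\gamma_{b_1}S)_D=\pm S_{D\triangle\{b_1,\dots,b_k\}}.
\]
The marked elements single out one row and one column, which meet in the \emph{corner} $\pm S_K$. We write $H^\circ(S)$ for the matrix with this row and this column deleted.
\end{defi}

We first bound the rank of a window matrix.

\begin{lemma}\label{lem:rank-skew}
In case (S), we have $\rk H(S)\le r\,2^k$ for all $S\in\sigma_r$.
\end{lemma}
\begin{proof}
The map $H$ is linear, and a bound on the rank is a closed condition. So it suffices to treat $S=a_1\wedge\dots\wedge a_d$.

Suppose that the blocks are disjoint from $D$. Let $u_1,\dots,u_n\in\Kbar^d$ be the columns of the matrix with rows $a_1,\dots,a_d$. The entry of $H(S)$ at $(b_1,\dots,b_k)$ is the determinant of $u_{b_1},\dots,u_{b_k}$ and the $d-k$ fixed vectors $u_i$, $i\in D$. Suppose instead that the blocks lie in $D$. Then the entry is the determinant, in $\Kbar^D$, of $e_{b_k},\dots,e_{b_1}$ and the projections of the fixed vectors $a_1,\dots,a_d$.

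In both situations, $H(S)=0$ if the fixed vectors are dependent. Otherwise we pass to the quotient by their span. The entry becomes a constant times a $k\times k$ determinant whose $j$-th column depends only on $b_j$. Laplace expansion along the columns in $\cR$ writes $H(S)$ as a sum of $\binom{k}{|\cR|}$ matrices of rank at most one.
\end{proof}

For Gaussian states, two blocks of equal size already give a general square matrix. We therefore keep the sizes of the row blocks far from those of the column blocks.

\begin{lemma}\label{lem:rank-gauss}
In case (G), suppose that all blocks have at least two elements, and that for all $i\in\cR$ and $j\in\cC$ one of the numbers $|B_i|,|B_j|$ is at least the square of the other. Put $\mu=\prod_j|B_j|$. Then $\rk H(S)\le r\,3^k\mu^{1/3}$ for all $S\in\sigma_r$.
\end{lemma}
\begin{proof}
Again it suffices to treat $S\in X$. Since $X$ is irreducible and contains $e_D$, we may also assume $S_D\neq0$, and we scale so that $S_D=1$. By Proposition~\ref{prop:gauss}(b), the entry of $H(S)$ at $(b_1,\dots,b_k)$ is
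\[
\sum_{\pi}\operatorname{sgn}(\pi)\prod_{\{i<j\}\in\pi}A_{b_ib_j},
\]
where $\pi$ runs over the perfect matchings of $[k]$. Given $\pi$, call $j\in[k]$ \emph{internal} if it lies on the same side of $\cR\sqcup\cC$ as its partner. Otherwise call it \emph{small} or \emph{large}, according to whether its block is smaller or larger than that of its partner. This labelling is the \emph{type} of $\pi$. There are at most $3^k$ types.

Fix a type that occurs, let $J$ be its set of small indices, and let $H'$ be the contribution of the matchings of this type. Each $j\in J$ has its own partner, whose block has at least $|B_j|^2$ elements. Hence $\prod_{j\in J}|B_j|\le\mu^{1/3}$.

A matching of the given type consists of four independent choices:
\begin{enumerate}
\item a perfect matching of the internal indices in $\cR$;
\item a bijection from the small indices in $\cC$ to the large indices in $\cR$ that increases block sizes;
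\item a perfect matching of the internal indices in $\cC$;
\item a bijection from the small indices in $\cR$ to the large indices in $\cC$ that increases block sizes.
\end{enumerate}
Its sign is the product of the signs of the four parts and a sign that depends only on the type. So the entry of $H'$ is, up to this sign, a product of four sums. Fix the values $b_j$ for $j\in J$. Then the first two sums depend only on the row, and the last two only on the column. Thus $H'$ is partitioned into $\prod_{j\in J}|B_j|$ submatrices of rank at most one, and $\rk H'\le\mu^{1/3}$.
\end{proof}

\begin{defi}
A window is \emph{deficient} if, for every $S\in\sigma_r$, the rank of $H(S)$ is smaller than the number of rows and smaller than the number of columns.
\end{defi}

The corner of a deficient window need not be determined by the other entries, as $S=e_K$ shows. The next lemma says that this cannot happen in a general basis.

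\begin{lemma}\label{lem:corner}
Consider a deficient window and a tensor $T\in\sigma_r$, and let $\rho=\max_{g\in G}\rk H(gT)$. Then $\rk H^\circ(gT)=\rho$ for some $g\in G$.
\end{lemma}
\begin{proof}
Choose $S\in GT$ with $\rk H(S)=\rho$. Let $b\in B_j\setminus\{t_j\}$ and $E=\gamma_b^+\gamma_{t_j}$. By the definition of a window, $E$ or $-E$ is a generator. We have $\gamma_cE-E\gamma_c=\delta_{cb}\gamma_{t_j}$, and the coordinate at $e_D$ vanishes on the image of $E$. Hence $1+xE$ changes the window matrix by adding $x$ times each entry with $b_j=t_j$ to the corresponding entry with $b_j=b$.

Let $h\in G$ be the product of the operators $1+x_b\gamma_b^+\gamma_{t_j}$ over all $j$ and all $b\in B_j\setminus\{t_j\}$. Then
\[
H(hS)=\Big(\bigotimes_{j\in\cR}h_j\Big)\,H(S)\,\Big(\bigotimes_{j\in\cC}h_j\Big)^{\mathsf T},\qquad h_j=1+\sum_{b\in B_j\setminus\{t_j\}}x_b\,e_be_{t_j}^{\mathsf T}.
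\]
In particular, $H(hS)$ has rank $\rho$. As the window is deficient, there is a vector $y\ne0$ with $y^{\mathsf T}H(S)=0$. Then $y^{\mathsf T}\bigotimes_{j\in\cR}h_j^{-1}$ is a relation among the rows of $H(hS)$. Its coefficient at the marked row is
\[
y^{\mathsf T}\bigotimes_{j\in\cR}\Big(e_{t_j}-\sum_{b\in B_j\setminus\{t_j\}}x_be_b\Big).
\]
This is a nonzero polynomial in the $x_b$, because different entries of $y$ multiply different monomials. So for general $x_b\in\Kbar$, the marked row of $H(hS)$ is a combination of the other rows. Likewise, the marked column is a combination of the other columns. Deleting both does not change the rank.
\end{proof}

\section{Polynomially many coordinates determine the tensor}\label{sec:recurrence}

We fix the parameters
\[
(Q,Z)=\begin{cases}(4,\ r^2n)&\text{in case (S)},\\ (3^{24},\ (rn)^{24})&\text{in case (G)},\end{cases}
\qquad k_0=\lfloor\log_2Z\rfloor+1,\qquad L=2Qk_0,
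\]
and put $\omega(p)=\max\{1,p/L\}$.

\begin{defi}
Let $K$ be an index set. The elements of $K\setminus K_0$ are its \emph{particles}, and the elements of $K_0\setminus K$ are its \emph{holes}. A particle $t$ has \emph{height} $t-|K_0|$, and a hole $t$ has \emph{height} $|K_0|+1-t$. The \emph{weight} $W(K)$ is the product of $\omega(p)$ over the heights $p$ of all particles and holes. We write
\[
\cF(R)=\{K: W(K)\le R\}.
\]
The set $K$ is \emph{light} if $W(K)\le Z^2$, and \emph{heavy} otherwise.
\end{defi}

There are no holes in case (G). A \emph{lowering move} replaces an element of $K$ by a smaller number outside $K$. In case (G), deleting two elements also counts as a lowering move.

\begin{lemma}\label{lem:weights}\leavevmode
\begin{enumerate}[(a)]
\item A lowering move does not increase $W$, and it decreases the sum of the elements.
\item We have $W(K')\le n^{|K\triangle K'|}\,W(K)$.
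\item We have $|\cF(R)|\le R^2(2Z)^{12Q}$, and $\cF(R)$ can be listed in time $\poly(n,r,R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\beta_t=\omega(t-|K_0|)$ for $t\notin K_0$ and $\beta_t=1/\omega(|K_0|+1-t)$ for $t\in K_0$. Then $W(K)$ is a constant times $\prod_{t\in K}\beta_t$. The sequence $\beta_t$ is nondecreasing, and it is at least $1$ in case (G). This gives (a). Part (b) holds because all factors of $W$ lie between $1$ and $n$.

For (c), we count all pairs consisting of a set of particle heights and a set of hole heights, with no restriction on their sizes. Since $\sum_{p\ge1}\omega(p)^{-2}\le L+\sum_{p>L}L^2/p^2\le2L$, the number of pairs of weight at most $R$ is at most
\[
R^2\sum_{\text{pairs}}W^{-2}\le R^2\prod_{p\ge1}\big(1+\omega(p)^{-2}\big)^2\le R^2e^{4L}\le R^2(2Z)^{12Q}.
\]
These pairs form a family that is closed under deleting elements, so they can be listed by adding one element at a time.
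\end{proof}

\begin{lemma}\label{lem:heavy}
For every heavy $K$, one can construct a deficient window at $K$ in which all entries other than the corner are, up to sign, coordinates at sets obtained from $K$ by one or more lowering moves. The blocks are found in time $\poly(n,\log r)$.
\end{lemma}
\begin{proof}
The particles or the holes of $K$ contribute a factor larger than $Z$ to $W(K)$. From the kind that does, take the elements of height at least $L$. If there are more than $k_0$ of them, keep only $k_0$. Call them $t_1,\dots,t_k$, and let $p_1,\dots,p_k$ be their heights.

We define a \emph{pool} of other elements, and a direction in which to read $[n]$.
\begin{itemize}
\item For particles in case (S), the pool is $[n]\setminus K$, and we read upwards. There are $d+p_j-1$ numbers below $t_j$, and at most $d-1$ of them lie in $K$.
\item For holes in case (S), the pool is $K$, and we read downwards. At most $d-p_j$ of the $d$ elements of $K$ lie below $t_j$.
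\item In case (G), the pool is $[n]\setminus\{t_1,\dots,t_k\}$, and we read upwards. There are $p_j-1$ numbers below $t_j$, and at most $k_0-1$ of them are missing from the pool.
\end{itemize}
In each case, at least $p_j-k_0$ elements of the pool are read before $t_j$. Number the pool in reading order. Let $B_j$ consist of $t_j$ and of those pool elements before $t_j$ whose number is congruent to $j$ modulo $k_0$. These blocks are disjoint. In case (S), they avoid $D=K\triangle\{t_1,\dots,t_k\}$ if the $t_j$ are particles, and they lie in $D$ if the $t_j$ are holes. Changing $b_j$ from $t_j$ to another element of $B_j$ applies a lowering move to $D\triangle\{b_1,\dots,b_k\}$.

We have $|B_j|\ge\lfloor p_j/k_0\rfloor$. Since $p_j/k_0\ge2Q$, this is at least $2Q$ and at least $p_j/(2k_0)=Q\,\omega(p_j)$. If $k=k_0$ we use the first bound, and otherwise the second. Either way,
\begin{align}\label{eq:product}
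\prod_{j=1}^k|B_j|>Q^kZ.
\end{align}

\emph{Case (S).} Assign the blocks one at a time to $\cR$ or $\cC$, always choosing a side on which the product of the block sizes is currently smallest. The two products then differ by a factor of at most $n$. By \eqref{eq:product}, both exceed $\sqrt{4^kZ/n}=r2^k$. The window is deficient by Lemma~\ref{lem:rank-skew}.

\emph{Case (G).} If $k$ is odd, discard one block together with its marked element. Then \eqref{eq:product} still holds with $Z/n$ in place of $Z$. Assign the blocks to the sides as before, but shrink each block as it is assigned, keeping its marked element. A row block is shrunk to the largest possible size of the form $2^{4^s}$, and a column block to the largest possible size of the form $2^{2\cdot4^s}$, where $s\ge0$. The hypothesis of Lemma~\ref{lem:rank-gauss} now holds. Each new size is at least the fourth root of the old one, so the product $\mu$ of the new sizes satisfies
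\[
\mu>(Q^kZ/n)^{1/4}\ge3^{6k}r^6n^3.
\]
The numbers of rows and of columns are both at least $\sqrt{\mu/n}>r3^k\mu^{1/3}$. Hence the window is deficient.
\end{proof}

We write $H_K$ for the matrix of this window. Different entries of $H_K$ belong to different index sets. So if $K\in\cF(R)$, then $H_K$ has at most $|\cF(R)|$ entries.

\begin{defi}
Let $T\in\sigma_r$ and $R\ge Z^2$. For heavy $K$, put $\rho_K=\max_{g\in G}\rk H_K(gT)$. An element $g\in G$ is \emph{$R$-good} for $T$ if $\rk H_K^\circ(gT)=\rho_K$ for all heavy $K\in\cF(R)$.
\end{defi}

The following theorem is the structural result on which both algorithms rest.

\begin{theorem}\label{thm:recurrence}
Let $T\in\sigma_r$ and $R\ge Z^2$.
\begin{enumerate}[(a)]
\item A random element of $G$ is $R$-good for $T$ with probability at least $1-m|\cF(R)|^2/|\Sigma|$.
\item Let $K$ be heavy and $S\in GT$, and let $P_K$ be an invertible $\rho_K\times\rho_K$ submatrix of $H_K^\circ(S)$. Let $u_K$ and $v_K^{\mathsf T}$ be the corresponding parts of the marked column and the marked row. Then
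\begin{align}\label{eq:recurrence}
\pm S_K=v_K^{\mathsf T}P_K^{-1}u_K,
\end{align}
where the sign is that of the corner, and the right side is $0$ if $\rho_K=0$.
\item Let $g$ be $R$-good for $T$. From the light coordinates of $gT$, one can compute in time $\poly(n,r,R)$ all coordinates of $gT$ in $\cF(R)$, together with the position of such a submatrix $P_K$ for every heavy $K\in\cF(R)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) By Lemmas~\ref{lem:word} and~\ref{lem:corner}, some $\rho_K\times\rho_K$ minor of $H_K^\circ(g(x)T)$ is a nonzero polynomial in $x$. Its degree is at most $m\rho_K\le m|\cF(R)|$. Apply the Schwartz--Zippel lemma and sum over $K$.

(b) Border $P_K$ with the marked row and column. The resulting matrix is singular, because $\rk H_K(S)\le\rho_K$. Hence the Schur complement of $P_K$ in it is zero.

(c) Go through the heavy sets in $\cF(R)$ by increasing sum of elements. By Lemmas~\ref{lem:weights}(a) and~\ref{lem:heavy}, all entries of $H_K(gT)$ except the corner are known when $K$ is reached. Find a largest invertible submatrix of $H_K^\circ(gT)$. It has size $\rho_K$ because $g$ is good, so (b) applies.
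\end{proof}

We call the submatrices found in (c) the \emph{pivots}.

\section{A reconstruction algorithm}\label{sec:algorithm}

We now prove Theorem~\ref{thm:intro-skew} and the first part of Theorem~\ref{thm:intro-gauss}.

\begin{theorem}\label{thm:reconstruction}
In each of the cases (S) and (G), let $T\in\sigma_r$ have coordinates in $\K$. There is a randomized algorithm which, given $r$, makes $\poly(n,r)$ nonadaptive queries to $T$, runs in time $\poly(n,r)$, and outputs a division-free arithmetic circuit for $F_T$.
\end{theorem}
\begin{proof}
Put $R=n^2Z^2$, take $|\Sigma|\ge3m|\cF(R)|^2$, and draw a random element $g=g(x)$. By Theorem~\ref{thm:recurrence}(a), we may assume that $g$ is $R$-good for $T$. Query the light coordinates of $gT$, and compute the pivots by Theorem~\ref{thm:recurrence}(c).

Let $E'_1,\dots,E'_\ell$ be any sequence of generators, and let $y_1,\dots,y_\ell$ be variables. Put
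\[
S^{(0)}=gT,\qquad S^{(s)}=(1+y_sE_s')S^{(s-1)}.
\]
We claim that a division-free circuit for the polynomial $S^{(\ell)}_{K_0}\in\K[y]$ can be constructed in time $\poly(n,r,\ell)$.

We first build a circuit with divisions that computes the light coordinates of $S^{(0)},S^{(1)},\dots$ in turn. Suppose that those of $S^{(s-1)}$ are available. We compute its heavy coordinates in $\cF(R)$ by \eqref{eq:recurrence}, in the same order and with the same pivot positions as for $gT$. This is correct over $\K(y)$ for two reasons. The rank of $H_K(S^{(s-1)})$ is at most $\rho_K$, since this holds for all values of $y$. And the pivots are invertible, since $S^{(s-1)}=gT$ at $y=0$. We invert them by Gaussian elimination, with the row exchanges that work at $y=0$. Then no divisor vanishes at $y=0$.

For each light $K$, the coordinate $S^{(s)}_K$ equals $S^{(s-1)}_K$ or $S_K^{(s-1)}\pm y_sS_{K'}^{(s-1)}$, where $|K\triangle K'|=2$. By Lemma~\ref{lem:weights}(b), the set $K'$ lies in $\cF(R)$. So we obtain the light coordinates of $S^{(s)}$, with $\poly(n,r)$ new gates. The set $K_0$ is light, and $S_{K_0}^{(\ell)}$ has degree at most $\ell$. Lemma~\ref{lem:divisions} now gives the claim.

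Consider the operator
\[
u(Y)=\prod_{i\le d<j}(1+Y_{ij}c_i^+c_j)\ \text{ in case (S)},\qquad
u(Y)=\prod_{i<j}(1+Y_{ij}c_jc_i)\ \text{ in case (G)}.
\]
Apply the claim to the sequence $E_m,\dots,E_1$, followed by the generators in $u(Y)$. The circuit is division-free, so we may substitute any values for its variables. Substituting $-x_m,\dots,-x_1$ for the first $m$ of them undoes $g$, and leaves a circuit for $(u(Y)T)_{K_0}$.

In case (G), this polynomial is $F_T(Y)$, because $\prod_{i<j}(1+Y_{ij}\,e_i\wedge e_j)=\sum_K(\pf Y_{K,K})\,e_K$. In case (S), it is $F_T(I\,|\,Y)$, where $I$ is the $d\times d$ identity matrix. We then use
\[
F_T(M_1\,|\,M_2)=\det(M_1)\,F_T(I\,|\,M_1^{-1}M_2),
\]
and apply Lemma~\ref{lem:divisions} once more, at the point $(I\,|\,0)$.
\end{proof}

\begin{algorithm}[t]
\caption{\textsc{Reconstruction from low border rank}}
\small
\begin{algorithmic}[1]
\Require An integer $r$ and query access to a tensor $T\in\sigma_r$.
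\Ensure A division-free circuit for $F_T$.
\State Draw a random $g\in G$ and query $(gT)_K$ for all light $K$.
\State Compute the pivots for all heavy $K\in\cF(n^2Z^2)$.
\For{each elementary factor of $u(Y)g^{-1}$, from right to left}
\State Add gates that extend the light coordinates to $\cF(n^2Z^2)$, using \eqref{eq:recurrence}.
\State Add gates that apply the factor, with a new variable as its parameter.
\EndFor
\State Take the coordinate at $K_0$ as output, and eliminate divisions at the origin.
\State Substitute the true parameters of $g^{-1}$. In case (S), pass from $(I\,|\,Y)$ to a general matrix.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Corollary~\ref{cor:debordering}]
Take $n=2d$. The linear map $T\mapsto F_T(I\,|\,Y)$ is injective, because the minors of $Y$ are linearly independent. So the image of $\sigma_r$ is closed. By the Cauchy--Binet formula, $\det(A+Y)$ is the image of the wedge product of the columns of $\binom{A}{I}$. Hence every polynomial in the corollary equals $F_T(I\,|\,Y)$ for some $T\in\sigma_r$ with coordinates in $\K$, and Theorem~\ref{thm:reconstruction} applies.
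\end{proof}

\begin{remark}
The border rank enters the proof only through the rank bounds of Lemmas~\ref{lem:rank-skew} and~\ref{lem:rank-gauss}. Theorem~\ref{thm:reconstruction} therefore holds for every tensor whose whole orbit satisfies these bounds.
\end{remark}

\section{A fermionic version of Vidal's theorem}\label{sec:simulation}

We work in case (G). Fix an integer $q\ge2$ and a number field $\K\subseteq\C$ that contains $\sqrt{-1}$ and is closed under complex conjugation. A \emph{gate} is a $\K$-linear combination of monomials of even degree in the operators $c_i,c_i^+$, where $i$ ranges over at most $q$ indices. Suitable unitary gates of this kind are universal for quantum computation \cite{BK02}. We do not require gates to be unitary.

\begin{theorem}\label{thm:simulation}
Let $U_1,\dots,U_N$ be gates, and suppose that each of the states $T^{(s)}=U_s\cdots U_1e_\emptyset$ has border Gaussian rank at most $r$. Given $r$, the gates, and sets $I\subseteq J\subseteq[n]$, a randomized algorithm computes the numbers
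\[
T^{(N)}_I\qquad\text{and}\qquad\sum_{K:\,K\cap J=I}\big|T_K^{(N)}\big|^2
\]
exactly. Its number of bit operations is polynomial in $n$, $r$ and the length of the input.
\end{theorem}
\begin{proof}
We first compute $T_\emptyset^{(N)}$. Put $R=n^{2q}Z^2$, and draw a random element $g=g(x)$ with $\Sigma=\{1,\dots,|\Sigma|\}$ of polynomial size. With probability at least $2/3$, the following two conditions hold.
\begin{enumerate}[(i)]
\item The element $g$ is $R$-good for all of $T^{(0)},\dots,T^{(N)}$.
\item For each $j\le m$, the state $(1+x_jE_j)\cdots(1+x_1E_1)e_\emptyset$ has a nonzero coordinate at $\emptyset$.
\end{enumerate}
For (i) this follows from Theorem~\ref{thm:recurrence}(a). The coordinates in (ii) are polynomials in $x$ with constant term $1$, so the Schwartz--Zippel lemma applies to them too. We assume (i) and (ii). If they fail, we stop the algorithm when its time bound is reached.

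\emph{The initial state.} By Proposition~\ref{prop:gauss}(b), each state in (ii) is determined by its coordinates at sets of size at most two, and its other coordinates are given by Pfaffians. The coordinates of size at most two of the next state depend on coordinates of size at most four of the previous one. So we can compute the light coordinates of $gT^{(0)}$.

\emph{Applying a gate.} We have $gT^{(s)}=(gU_sg^{-1})\,gT^{(s-1)}$. Conjugation by an elementary operator preserves the linear span of the $c_i$ and $c_i^+$. The gate $U_s$ is a combination of monomials of degree at most $2q$. Hence $gU_sg^{-1}$ is an explicit combination of $n^{O(q)}$ such monomials. Each monomial sends a basis vector to zero or to a signed basis vector, and changes at most $2q$ elements of its index set. By Lemma~\ref{lem:weights}(b), the light coordinates of $gT^{(s)}$ are therefore explicit linear combinations of the coordinates of $gT^{(s-1)}$ in $\cF(R)$. Those are provided by Theorem~\ref{thm:recurrence}(c).

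\emph{Reading the result.} The polynomial $\varphi(z)=(g(zx)^{-1}gT^{(N)})_\emptyset$ has degree at most $m$, and $\varphi(1)=T_\emptyset^{(N)}$. For an integer $z$, we try to compute $\varphi(z)$ by applying the $m$ factors of $g(zx)^{-1}$ one at a time, using \eqref{eq:recurrence} with the pivot positions of $gT^{(N)}$. By Theorem~\ref{thm:recurrence}(b), either we meet a singular pivot or the result is correct. There are polynomially many pivot determinants. Each is a polynomial in $z$ of polynomial degree that is nonzero at $z=0$. So polynomially many attempts give $m+1$ values of $\varphi$, and we interpolate.

\emph{Bit lengths.} Every stored coordinate is a coordinate of a product of polynomially many explicit operators applied to $e_\emptyset$. Hence it has polynomial bit length. Each new coordinate is obtained from stored ones by exact linear algebra, which takes polynomial time.

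It remains to reduce the two quantities in the theorem to a coordinate at $\emptyset$. For $T_I^{(N)}$, we may assume that $|I|$ is even. Pair up the elements of $I$, and append the gate $(c_i+c_i^+)(c_j+c_j^+)$ for each pair. By Proposition~\ref{prop:gauss}(a), these gates do not increase the border Gaussian rank. They move the coordinate at $I$ to $\emptyset$, with a known sign.

For the sum, append the gates $c_j^+c_j$ for $j\in I$ and $c_jc_j^+$ for $j\in J\setminus I$. They do not increase the border Gaussian rank either, and the sum is $\|S\|^2$ for the resulting state $S$. Now take $2n$ modes. Run the circuit on the first $n$ modes and then its complex conjugate on the last $n$ modes. Since the gates are even, this produces $S\wedge S'$, where $S'$ is the shifted conjugate of $S$. By Proposition~\ref{prop:gauss}(a), all intermediate states have border Gaussian rank at most $r^2$. Finally, append the elementary operators $1+\sqrt{-1}\,c_{n+j}c_j$ for $j\in[n]$. The coordinate at $\emptyset$ becomes
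\[
\sum_K(\sqrt{-1})^{|K|}(-1)^{\binom{|K|}2}S_K\overline{S_K}=\|S\|^2,
\]
because $|K|$ is even. We compute it by the first part of the proof, with $2n$ and $r^2$ in place of $n$ and $r$.
\end{proof}

\begin{remark}
For unitary gates, the sums in Theorem~\ref{thm:simulation} are the marginals of the output distribution, so one can sample from it one mode at a time. Slater determinants of even order are Gaussian. The theorem thus covers circuits that preserve the number of particles and keep the border skew rank polynomial. If the number of particles is odd, add one occupied mode that no gate touches.
\end{remark}

\appendix

\section{Examples}

We illustrate the recurrence \eqref{eq:recurrence} on a small window. Take $n=6$, $d=2$, $r=1$ and $K=\{5,6\}$. Let $B_1=\{1,2,5\}$ index the rows and $B_2=\{3,4,6\}$ the columns, with marked elements $5$ and $6$. Then $D=\emptyset$. For $T=a\wedge b$, the entry of $H(T)$ at $(i,j)$ is $a_ib_j-a_jb_i$. This $3\times3$ matrix has rank at most two, so the window is deficient.

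For $a=(1,1,1,1,1,1)$ and $b=(1,2,3,4,5,6)$, we get
\[
H(T)=\begin{pmatrix}2&3&5\\1&2&4\\-2&-1&T_{\{5,6\}}\end{pmatrix}.
\]
The upper left $2\times2$ block is a pivot, and
\[
T_{\{5,6\}}=\begin{pmatrix}-2&-1\end{pmatrix}\begin{pmatrix}2&3\\1&2\end{pmatrix}^{-1}\begin{pmatrix}5\\4\end{pmatrix}=1,
\]
in agreement with $a_5b_6-a_6b_5=1$.

The random change of basis cannot be omitted. The tensor $T=e_5\wedge e_6$ has $\rho_K=2$, but in the standard basis all entries of $H(T)$ other than the corner are zero. So there is no pivot, and the other entries do not distinguish $T$ from its multiples.

\end{document}
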